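\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}

\title[Odd partitions and the Hilbert Property]{Odd partitions and the Hilbert Property on Jacobian Kummer varieties}
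\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gvirtz-Chen and Huang proved that, over a finitely generated field of characteristic zero, the Kummer variety of a hyperelliptic Jacobian has the Hilbert Property if the curve has genus $2$ or odd degree. They asked whether the hypothesis on the degree can be removed.

We extend their theorem to all Hilbertian fields of characteristic zero and to all Galois covers of the line, and we show that the hypothesis cannot be removed in any genus $g\geq 3$. For $g\geq 4$ we find the exact condition. The Kummer variety of the generic hyperelliptic curve with Galois group $G\subset S_{2g+2}$ has the Hilbert Property if and only if $G$ preserves a partition of the Weierstrass points into two sets of odd size. The proof determines the Mordell--Weil rank of every quadratic twist of the generic hyperelliptic Jacobian.
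\end{abstract}
\maketitle

\section{Introduction}
This article determines how far the Hilbert Property extends among the Kummer varieties of hyperelliptic Jacobians.

\subsection{Background}
Let $X$ be a geometrically integral variety over a field $K$ of characteristic $0$. A subset of $X(K)$ is \emph{thin} if, away from a proper closed subset, it lies in the union of finitely many sets $\phi_i(Y_i(K))$, where the $\phi_i:Y_i\to X$ are covers of degree $>1$ (see \cite[\S3]{Serre}). The variety $X$ has the \emph{Hilbert Property} if $X(K)$ is not thin, and $K$ is \emph{Hilbertian} if this holds for $\BP^1_K$. Examples of Hilbertian fields are number fields, their abelian extensions, and finitely generated transcendental extensions of arbitrary fields. We refer to \cite{FJ} for a survey.

Corvaja and Zannier \cite{CZ} asked whether a smooth, projective, simply connected variety over a number field has the Hilbert Property as soon as its rational points are Zariski dense. The same statement over finitely generated fields is \cite[Conjecture 1.2]{GH}. Kummer varieties, the desingularisations of the quotients $\Kum(A)=A/\{\pm1\}$ of abelian varieties, are simply connected \cite{Spanier} and provide a natural test. Demeio \cite{Demeio} treated products of two elliptic curves of positive rank. After a finite extension of the ground field, the Hilbert Property is known for all Kummer surfaces by Gvirtz-Chen and Mezzedimi \cite{GM}, and for generalised Kummer varieties by Xu \cite{Xu}.

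Our starting point is the work of Gvirtz-Chen and Huang \cite[Theorems 1.3--1.5]{GH}. Let $H$ be a hyperelliptic curve of genus $g\geq2$ over a finitely generated field of characteristic $0$. They prove the Hilbert Property for the Kummer quotient of the Albanese torsor $\Alb^1(H)$. They deduce it for $\Kum(\Jac(H))$ when $g=2$, when $H$ has odd degree, and more generally when $H$ has a rational divisor class of degree $1$ fixed by the hyperelliptic involution. In \cite[\S1.3]{GH} they raise the problem of removing this restriction for $g\geq 3$.

\subsection{Main results and discussion}
\begin{definition}
An \emph{odd partition} of a set with $2g+2$ elements is an unordered partition into two subsets of odd size. A \emph{rational odd partition} of $H$ is a Galois-stable odd partition of its Weierstrass points.
\end{definition}
The condition on divisor classes above amounts to the existence of a rational odd partition (see \S\ref{sec:notation}). Our first result removes finite generation from the theorems of \cite{GH}, and replaces the hyperelliptic involution by any finite group with rational quotient.

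\begin{theorem}\label{thm:positive}
Let $K$ be a Hilbertian field of characteristic $0$. Let $C$ be a smooth, projective, geometrically integral curve of genus $\geq2$ over $K$, and let $C\to\BP^1_K$ be a finite morphism which is geometrically Galois with group $G$. Then $\Alb^1(C)/G$ has the Hilbert Property.

In particular, if $H$ is a hyperelliptic curve over $K$ which has genus $2$ or has a rational odd partition, then $\Kum(\Jac(H))$ has the Hilbert Property.
\end{theorem}

The assumption that $K$ be Hilbertian is necessary \cite[p.~20, Exercise 1]{Serre}. Our main result is that the assumption on $H$ is optimal too. For a field $k$ of characteristic $0$ and a subgroup $G\subset S_{2g+2}$, the \emph{generic hyperelliptic curve with Galois group $G$} is
\[H_G:\ y^2=\prod_{i=1}^{2g+2}(x-w_i)\qquad\text{over}\qquad K_G=k(w_1,\dots,w_{2g+2})^G,\]
where the $w_i$ are indeterminates. The field $K_G$ is Hilbertian, and it is finitely generated if $k=\BQ$.

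\begin{theorem}\label{thm:iff}
Let $g\geq4$. The $K_G$-points of $\Kum(\Jac(H_G))$ are Zariski dense. This variety has the Hilbert Property if and only if $G$ stabilises an odd partition of $\{1,\dots,2g+2\}$.
\end{theorem}

For instance, the Hilbert Property fails for $y^2=x^{2g+2}+a_1x^{2g+1}+\dots+a_{2g+2}$ over $\BQ(a_1,\dots,a_{2g+2})$. Genus $3$ needs a different construction.

\begin{theorem}\label{thm:three}
Let $K=\BQ(p,q,t)$, and let $H$ be the hyperelliptic curve of genus $3$ over $K$ given by
\[y^2=x^4-x-1,\qquad w^2=t(x-p)(x-q).\]
Then the $K$-points of $\Kum(\Jac(H))$ form a Zariski dense thin set.
\end{theorem}

Thus $g=2$ is the only genus in which $\Kum(\Jac(H))$ has the Hilbert Property for all hyperelliptic curves over all finitely generated fields of characteristic $0$. This answers the problem of \cite{GH} in the setting in which it was posed. It also shows that \cite[Conjecture 1.2]{GH} fails for Jacobian Kummer varieties of every dimension $\geq3$.

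Two questions are not settled here. Our negative results use transcendental parameters, so the case of curves over number fields without a rational odd partition remains open. We also do not know whether Theorem~\ref{thm:iff} holds for $g=3$.

\subsection{Strategy and outline}
For Theorem~\ref{thm:positive} we keep two ideas of \cite{GH}: the rational curves obtained from multiples of $C$, and the coprimality argument for \'etale covers. Ramified covers are handled in \cite{GH} by the arithmetic theorem of \cite{CDJLZ}. We use instead an irreducibility theorem over $\BC$, based on the fact that large multiples of a small disc approximate a straight line in the Jacobian. Linear limits of this kind are used by Xie and Yuan \cite{XY}. For related results on ramified covers see Campana--Winkelmann \cite{CW} and Javanpeykar \cite{Jav}.

For the negative results, let $\tau$ be the hyperelliptic involution. A point $P$ on a quadratic twist $H^d$ gives a point $P-\tau P$ on $\Jac(H^d)$, and hence rational points on the Kummer variety, which we call \emph{tautological}. Without a rational odd partition these form a thin set. The main task is to show that there are essentially no other points.

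\begin{theorem}\label{thm:rank}
Let $g\geq4$ and $d\in K_G^\times$. Up to $\tau$, the curve $H_G^d$ has at most one $K_G$-point $P$ which is not a Weierstrass point. If there is none, then $\Jac(H_G^d)(K_G)$ has rank $0$. Otherwise it has rank $1$, and $P-\tau P$ has infinite order.
\end{theorem}

The closest earlier result is due to Voisin \cite[Theorem 1.7]{Voisin26}, who determines the rational sections of the Kummer fibration over $\mathcal M_4$ in the course of a study of Chow rings. The case of $\mathcal M_g$ with $g\geq5$ is a conjecture of Farkas and Pirola \cite[Conjecture 1.8]{Voisin26}. Theorem~\ref{thm:rank} is a hyperelliptic counterpart for all $g\geq4$.

To prove it, we observe that an open part of the total space of the family $(H\times H)/(\tau,\tau)$ is open in an affine space, so that its Chow group $\CH^2$ vanishes. Following the method of Mumford and Voisin \cite{Mumford,Voisin94}, we turn this into a quadratic relation for the derivative of a section, in the sense of Manin \cite{Manin}. We then solve and integrate this relation. In genus $3$, rational points become rational curves on a Kummer threefold. There we combine a parity argument of Naranjo and Pirola \cite[\S3]{NP} with the Euler--Poisson--Darboux equation.

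Notation is fixed in \S\ref{sec:notation}. The irreducibility theorem is proved in \S\ref{sec:pullback}, and tautological points are studied in \S\ref{sec:taut}. The generic curve is treated in \S\ref{sec:generic} and the curve of genus $3$ in \S\ref{sec:three}. The main theorems are deduced in \S\ref{sec:proofs}.

\section{Notation, conventions and preliminaries}\label{sec:notation}
All fields have characteristic $0$. A \emph{cover} is a finite surjective morphism with normal, geometrically integral source. For a curve $C$, the torsor $\Alb^1(C)$ parametrises divisor classes of degree $1$.

A \emph{hyperelliptic curve} $H$ over $K$ is a smooth projective double cover of $\BP^1_K$ of genus $g\geq2$. We write $h$ for the class of a fibre, $J=\Jac(H)$, and $\pi:J\to X=\Kum(J)$ for the quotient map. For $P\in H(\ov K)$ we put
\[\mu(P)=P-\tau P=2P-h\in J(\ov K).\]
For $d\in K^\times$ we identify $J^d(K)$ with the set of points of $J(\ov K)$ which are fixed by every element of $\Gal(\ov K/K)$ fixing $\sqrt d$, and negated by every other element. We describe $H^d(K)\subset H(\ov K)$ in the same way, using $\tau$. Then $X(K)=\bigcup_d\pi(J^d(K))$.

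The involution $\tau$ acts on $\Alb^1(H)$ by $b\mapsto h-b$, with fixed locus $T=\{b:2b=h\}$. A set $S$ of Weierstrass points of odd size defines the point $\sum_{w\in S}w-\frac{|S|-1}2h$ of $T$. By the usual description of $J[2]$, this gives a Galois-equivariant bijection between odd partitions and $T(\ov K)$. So $H$ has a rational odd partition if and only if $T(K)\neq\emptyset$.

We shall use the following standard fact.

\begin{lemma}\label{le:monodromy}
Let $B\subset\BP^1(\BC)$ be a set of odd cardinality $\geq3$. Consider a family of double covers of $\BP^1$ branched at $B\cup\{p\}$, with parameter $p$. Every finite index subgroup of the monodromy group acts irreducibly on the first homology with complex coefficients. The local monodromy at $p=b$ has infinite order if and only if $b\in B$. In particular, the geometric generic Jacobian is simple, has endomorphism ring $\BZ$, and is not isogenous to a constant abelian variety.
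\end{lemma}
\begin{proof}
Up to sign, the local monodromy is trivial outside $B$, and at $b\in B$ it is a non-trivial transvection along a vanishing cycle $\delta_b$. For a standard system of paths the $\delta_b$ span the homology and have pairwise intersection numbers $\pm1$. Consider a non-zero subspace stable under positive powers of these transvections. It fails to be orthogonal to some $\delta_b$, so it contains this $\delta_b$, and then it contains all of them.
\end{proof}

\section{Pullbacks along covers}\label{sec:pullback}

\begin{proposition}\label{prop:bertini}
Let $\iota:C\to A$ be an Abel--Jacobi embedding of a complex curve in its Jacobian. Let $Y\to A$ be a Galois cover with group $\Gamma$, \'etale over a dense Zariski open set $A^0$. For all sufficiently large $n$ coprime to $|\Gamma|$ and all $a\in A$, the map $\psi=a+n\iota$ has the following property: $\psi^{-1}(A^0)$ is non-empty, and the pullback of $Y$ to it is irreducible.
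\end{proposition}
\begin{proof}
Put $\Delta=A\setminus A^0$, and let $Y^0$ be the preimage of $A^0$. Each class in $H^1(A,\BZ)$ is the real part of a holomorphic form. Choose $P_0\in C$ at which none of these countably many non-zero forms vanishes after restriction to $C$. Let $z$ be a local coordinate at $P_0$ and let $v=d\iota(\partial_z)|_{P_0}$. No non-trivial character of the real torus $A$ is trivial on $\BC v$. Hence each \emph{line}
\[\lambda_a:\BC\to A,\qquad z\mapsto a+zv,\]
has dense image for the analytic topology. In particular $\lambda_a^{-1}(\Delta)$ is discrete.

For $y\in Y^0$ above $a$, let $\Gamma_y\subset\Gamma$ be the monodromy group of $\pi_1(\lambda_a^{-1}(A^0),0)$ computed at $y$. It is generated by finitely many loops, so $\Gamma_{y'}\supset\Gamma_y$ for $y'$ near $y$. Its order depends only on $a$ and is constant along each line. The set of $a$ where this order is maximal is open, so it meets every line, and therefore it is all of $A^0$. Thus $\Gamma_y$ is locally constant. As $Y^0$ is connected, it is a fixed subgroup $\Gamma'$. Since $\Gamma_{\gamma y}=\gamma\Gamma_y\gamma^{-1}$, this subgroup is normal.

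The vector field $v$ is not everywhere tangent to a divisorial component of $\Delta$, since that component would otherwise contain a line. So each such component is crossed transversally by a line at a smooth point of $\Delta$, and $\Gamma'$ contains its inertia groups. By purity of the branch locus, $Y/\Gamma'\to A$ is \'etale.

We claim that for large $n$ the monodromy group of $\psi^{-1}(A^0)$ is defined and contains $\Gamma'$. Suppose that this fails for maps $\psi_j=a_j+n_j\iota$ with $n_j\to\infty$. We may assume that $\psi_j(P_0)$ tends to a point $a$. Then $z\mapsto\psi_j(z/n_j)$ converges to $\lambda_a$ uniformly on compact sets. Finitely many loops in $\lambda_a^{-1}(A^0)$ generate $\Gamma'$. For large $j$ their images under $z\mapsto\psi_j(z/n_j)$ lie in $A^0$ and have the same monodromy, which is a contradiction.

Finally, $\Gamma/\Gamma'$ is a quotient of $\pi_1(A)$ of order prime to $n$, and the image of $\pi_1(\psi^{-1}(A^0))$ in $\pi_1(A)$ is $n\pi_1(A)$. So the monodromy group also surjects onto $\Gamma/\Gamma'$, and it equals $\Gamma$.
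\end{proof}

\section{Tautological points on Jacobian Kummer varieties}\label{sec:taut}
Let $H$ be a hyperelliptic curve over $K$.

\begin{definition}
A point of $X(K)$ is \emph{tautological} if it is of the form $\pi(\nu)$, where $\nu\in J^d(K)$ and $N\nu=\psi(\mu(P))$ for some $N\geq1$, $\psi\in\End_K(J)$ and $P\in H^d(K)$.
\end{definition}

\begin{proposition}\label{prop:thin}
If $T(K)=\emptyset$, then the tautological points, together with the images of torsion points, form a thin subset of $X(K)$.
\end{proposition}
\begin{proof}
Let $K_0$ be the field of definition of the Weierstrass points and let $K_\infty=K_0(J[2^\infty])$. The compact $2$-adic Lie group $\Gal(K_\infty/K_0)$ is topologically finitely generated. So the compositum $K_1$ of the quadratic extensions of $K_0$ inside $K_\infty$ is finite over $K$.

Over $K_0$ the cover $\pi\circ[2]:J\to X$ is Galois with group $J[2]\times\{\pm1\}$. By \cite[Propositions 3.2.1 and 3.3.1]{Serre}, its fibres over the points of $X(K)$ outside a thin set are \'etale, and irreducible over $K_1$. Let $\pi(\nu)$, with $\nu\in J^d(K)$, be such a point. Its fibre defines an extension of $K_0$ of exponent $2$ which is linearly disjoint from $K_1$, and hence from $K_\infty$. Therefore $\sqrt d\notin K_\infty$, and the Kummer homomorphism
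\[\kappa_\nu:\Gal\big(\ov K/K_\infty(\sqrt d)\big)\to T_2J\]
to the Tate module is surjective modulo $2$, hence surjective. In particular $\nu$ is not torsion.

Suppose that $N\nu=\psi(\mu(P))$ with $P\in H^d(K)$. Choose a Weierstrass point $w$, so that $\mu(P)=2(P-w)$. Then $N\kappa_\nu=2\psi\kappa_{P-w}$. Thus $\psi$ is an isogeny, and $\frac N2\psi^{-1}$ maps $T_2J$ into itself. So $\chi=m\frac N2\psi^{-1}$ lies in $\End_K(J)$ for some odd $m$. The point
\[z=m(P-w)-\chi(\nu)\]
is torsion. After multiplying $m$ by an odd number we may assume that $z\in J[2^\infty]$. An automorphism which fixes $K_\infty$ and negates $\sqrt d$ both fixes and negates $z$. Hence $2z=0$, and the class
\[b=mP-\tfrac{m-1}2h-\chi(\nu)\]
of degree $1$ satisfies $2b=h$. Every element of $\Gal(\ov K/K)$ sends $b$ to $b$ or to $h-b=b$. So $b\in T(K)$, contrary to assumption.
\end{proof}

\section{Rational points on the generic Jacobian Kummer variety}\label{sec:generic}
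Throughout this section $g\geq4$, $K=\BC(e_1,\dots,e_{2g-1})$, $F=\ov K$, and
\[H:\ y^2=f(x)=\prod_{i=1}^{2g+1}(x-e_i),\qquad e_{2g}=0,\quad e_{2g+1}=1.\]

\begin{proposition}\label{prop:generic}
\begin{enumerate}[\upshape(i)]
\item If $P_1,P_2,P_3\in H(F)$ are non-Weierstrass points with distinct $x$-coordinates, then the $\mu(P_i)$ are linearly independent in $J(F)\otimes\BQ$.
\item If $d\in K^\times$ and $\nu\in J^d(K)$, then $\nu\in\BQ\mu(P)$ in $J(F)\otimes\BQ$ for some $P\in H(F)$.
\end{enumerate}
\end{proposition}

\subsection{The Gauss--Manin connection}
Let $\Omega=\Omega^1_{F/\BC}$ and $V=H^1_{\mathrm{dR}}(H_F/F)$. Let $W\subset V$ be the space of holomorphic differentials. For $\eta=R(x)dx/y$ with $R\in F(x)$ we write $\eta(t)=R(t)$. This identifies $W$ with the polynomials of degree $\leq g-1$. Let $v(t)\in W^*$ be evaluation at $t$. On differentials without residues we use the pairing
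\[\langle\alpha,\theta\rangle=-\frac12\sum_Q\Res_Q\Big(\alpha\int\theta\Big).\]
It is a constant multiple of the cup product on $V$. So it is horizontal and symplectic, and $W$ is Lagrangian.

Call $\eta=R(x)dx/y$ \emph{admissible} if its residues lie in $\BC$. Let $\xi$ be a derivation of $F/\BC$ and let $\wt\xi$ be any extension to $F(H)$. The Lie derivative $L_{\wt\xi}\eta$ has no residues, and its class $\nabla_\xi\eta\in V$ is the Gauss--Manin derivative of the class of $\eta$ on the complement of its poles. So $\nabla\eta\in V\otimes\Omega$ and $\nabla\nabla\eta=0$.

For $t\in F$ with $f(t)\neq0$, put
\[\rho_t(x)=\frac{f(t)}{t(t-1)}\cdot\frac{x(x-1)}{t-x},\qquad \xi_t=\sum_{i=1}^{2g-1}\rho_t(e_i)\frac{\partial}{\partial e_i},\qquad\nabla_t=\nabla_{\xi_t}.\]
Note that $\xi_t(e_i)=\rho_t(e_i)$ also for $i=2g,2g+1$. For $r\in\Omega$ write $r(t)=r(\xi_t)$. By Lagrange interpolation, this identifies $\Omega$ with the polynomials in $t$ of degree $\leq2g-2$.

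\begin{lemma}\label{le:formula}
Let $\alpha\in W$, and let $\eta$ be admissible with no pole above $x=t$.
\begin{enumerate}[\upshape(a)]
\item If the quadratic differential $\alpha\eta$ is regular, then $\langle\alpha,\nabla_t\eta\rangle=\alpha(t)\eta(t)$.
\item If $\eta$ has only simple poles $Q=(x_Q,y_Q)$, with residues $n_Q$, then
\[\langle\alpha,\nabla_t\eta\rangle=\alpha(t)\eta(t)+\frac12\sum_Qn_Q\frac{\alpha(x_Q)}{y_Q}\big(\xi_t(x_Q)-\rho_t(x_Q)\big).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Extend $\xi_t$ by $\wt\xi(x)=\rho_t(x)$. Then
\[\frac{\wt\xi(y)}y=\frac12\sum_i\frac{\rho_t(x)-\rho_t(e_i)}{x-e_i}.\]
As $\rho_t(x)/x$ is regular at infinity, $\wt\xi$ preserves the local ring of every point not above $t$. At a point $Q$ with uniformiser $\zeta$ write $\wt\xi=\xi_Q+Z$, where $\xi_Q$ differentiates the coefficients of Laurent series in $\zeta$ and $Z=\wt\xi(\zeta)\partial_\zeta$. A primitive of $L_{\wt\xi}\eta$ at $Q$ is $i_Z\eta+\int L_{\xi_Q}\eta$. In both cases $\alpha\int L_{\xi_Q}\eta$ is regular, so the contribution of $Q$ is $-\frac12\Res_Q(\alpha\, i_Z\eta)$.

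Since $\Res_{x=t}\rho_t(x)dx=-f(t)$, the two points above $t$ together contribute $\alpha(t)\eta(t)$. Any other point at which $\alpha\eta$ is regular contributes $0$. A simple pole $Q$ of $\eta$ is not a Weierstrass point, as $\eta$ is odd. There we may take $\zeta=x-x_Q$, so that $Z=(\rho_t(x)-\xi_t(x_Q))\partial_x$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}(i)]
Suppose that $\sum n_i(P_i-\tau P_i)=\dv\varphi$. Then $\eta=d\varphi/\varphi$ is admissible, and $\nabla\eta=0$ because $L_{\wt\xi}\eta=d(\wt\xi\varphi/\varphi)$. As $g\geq4$, some non-zero $\alpha\in W$ vanishes at all three $P_i$. Lemma~\ref{le:formula}(a) gives $\eta=0$, so all $n_i$ vanish.
\end{proof}

\subsection{A quadratic relation}
Let $S^0\subset H\times H$ be the open set of pairs of non-Weierstrass points with distinct $x$-coordinates, and let $Y^0=S^0/(\tau,\tau)$. The next lemma is where the choice of the ground field $K$ matters.

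\begin{lemma}\label{le:chow}
The $K$-surface $Y^0$ satisfies $\CH_0(Y^0)=0$.
\end{lemma}
\begin{proof}
The surface $Y^0$ is the generic fibre, over the space of the $e_i$, of the complex variety
\[\mathcal Y=\{(e_1,\dots,e_{2g-1},x,x',z):\ e_1,\dots,e_{2g+1},x,x'\text{ distinct},\ z^2=f(x)/f(x')\}.\]
Put $u_i=(x-e_i)/(x'-e_i)$ for $1\leq i\leq 2g+1$. These are the images of the $e_i$ under the M\"obius transformation taking $x,x',\infty$ to $0,\infty,1$. So they identify the space of tuples $(e_1,\dots,e_{2g-1},x,x')$, which is $\mathcal M_{0,2g+4}$, with an open subset of $\BA^{2g+1}$. The equation of $\mathcal Y$ becomes $z^2=u_1\cdots u_{2g+1}$. Hence $(u_1,\dots,u_{2g},z)$ is an open immersion of $\mathcal Y$ into $\BA^{2g+1}$. Thus $\CH^2(\mathcal Y)=0$, and this group surjects onto $\CH^2(Y^0)$.
\end{proof}

Fix $\nu\in J^d(K)$. The curve $H^d$ has a rational point, so $\nu$ is represented by a $K$-rational divisor $D'$ on $H^d$. The divisor $D=D'-\tau D'=\sum n_QQ$ on $H_F$ represents $2\nu$. It satisfies $\tau D=-D$, and its Galois conjugates are $\pm D$. Let $\eta$ be an admissible differential with simple poles and residue divisor $D$. Define $a(t)\in W^*$ by
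\[a(t)(\alpha)=\langle\alpha,\nabla_t\eta\rangle .\]
This is a polynomial in $t$ of degree $\leq 2g-2$.

\begin{lemma}\label{le:relation}
For all $t_1,t_2\in F$ we have $v(t_1)\wedge a(t_1)\wedge v(t_2)\wedge a(t_2)=0$ in $\bigwedge^4W^*$.
\end{lemma}
\begin{proof}
We may assume that $t_1,t_2$ are distinct and avoid the $e_i$ and the $x_Q$. We have to show that
\begin{equation}\label{eq:det}
a(t_1)(\alpha)\,a(t_2)(\beta)-a(t_2)(\alpha)\,a(t_1)(\beta)=0
\end{equation}
whenever $\alpha,\beta\in W$ both vanish at $t_1$ and $t_2$.

Let $N\subset\Omega$ be the annihilator of $\xi_{t_1},\xi_{t_2}$, and let $\epsilon_1,\epsilon_2$ be the dual basis of $\Omega/N$. For a smooth $F$-variety $S$ put $\CE_S=\Omega^1_{S/\BC}/(N\otimes\mathcal O_S)$. This sheaf is an extension of $\Omega^1_{S/F}$ by $\mathcal O_S\epsilon_1\oplus\mathcal O_S\epsilon_2$, and its sections can be pulled back along $F$-morphisms. Consider
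\[\wt\alpha=\frac{\alpha(x)}y\big(dx-\rho_{t_1}(x)\epsilon_1-\rho_{t_2}(x)\epsilon_2\big).\]
This is a global section of $\CE_H$. Indeed, $\alpha(x)$ cancels the poles at $t_1$ and $t_2$. At $x=e_i$ the bracket equals $d(x-e_i)-\sum_j(\rho_{t_j}(x)-\rho_{t_j}(e_i))\epsilon_j$, which is divisible by $y$. At infinity the bracket divided by $x$ has at most a simple pole, while $x\alpha(x)/y$ vanishes. Define $\wt\beta$ likewise, and put $\Theta=\mathrm{pr}_1^*\wt\alpha\wedge\mathrm{pr}_2^*\wt\beta$ on $H_F\times H_F$.

For a zero-cycle $z=\sum m_iz_i$ let $\Theta(z)=\sum m_iz_i^*\Theta\in F\epsilon_1\wedge\epsilon_2$. By Lemma~\ref{le:formula}(b), the coefficient of $\Theta(D\times D)$ is four times the left side of \eqref{eq:det}.

The value $\Theta(z)$ depends only on the rational equivalence class of $z$. To see this, let $C$ be a smooth projective curve mapping to $H_F\times H_F$, and let $\varphi\in F(C)^\times$. Then $\frac{d\varphi}\varphi\wedge\Theta|_C$ is a rational section of $\bigwedge^3\CE_C=\Omega^1_{C/F}\otimes(\epsilon_1\wedge\epsilon_2)$. Its residue at a point $c$ is $\ord_c(\varphi)\,c^*\Theta$, and the residues sum to zero.

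The cycle $D\times D$ is defined over $K$ and invariant under $(\tau,\tau)$. So its restriction to $S^0$ is pulled back from $Y^0$. By Lemma~\ref{le:chow}, $D\times D$ is rationally equivalent to a cycle supported outside $S^0$. It remains to check that $\Theta$ vanishes on each point outside $S^0$. The forms $\wt\alpha$ and $\wt\beta$ are odd under $\tau$, so $\Theta(Q,Q')=0$ if $Q$ or $Q'$ is a Weierstrass point. The equivalence $(Q,Q)+(\tau Q,\tau Q)\sim2(\infty,\infty)$ then gives $\Theta(Q,Q)=0$. Finally $\Theta(Q,\tau Q)=-\Theta(Q,Q)=0$.
\end{proof}

\subsection{Two lemmas on periods}
\begin{lemma}\label{le:rankone}
If $\omega\in V$ and $r\in\Omega$ satisfy $\nabla(\omega\otimes r)=0$, then $\omega\otimes r=0$.
\end{lemma}
\begin{proof}
Suppose that $\omega$ and $r$ are non-zero. Consider the periods $\Pi_\gamma=\int_\gamma\omega$ as local analytic functions of the $e_i$. The classes $\gamma\in H_1(H,\BC)$ with $\Pi_\gamma=0$ form a proper subspace stable under a finite index subgroup of the monodromy group. By Lemma~\ref{le:monodromy} this subspace is zero. By hypothesis $d(\Pi_\gamma r)=0$ for all $\gamma$. So the differential of every ratio of periods is proportional to $r$.

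Work near a general point of the locus $e_1=e_2$, $e_3=e_4$, with coordinates $q_1=e_1-e_2$, $q_2=e_3-e_4$ and $z=(z_1,\dots,z_{2g-3})$. Let $\delta_1,\delta_2$ be the vanishing cycles, and choose cycles $\gamma_1,\gamma_2$ for which $(\gamma_i\cdot\delta_j)$ is the identity matrix. Apply the Picard--Lefschetz formula and the moderate growth of periods to a $K$-rational basis of $V$. This gives
\[\Pi_{\delta_1}/\Pi_{\delta_2}=\varphi,\qquad\pm\pi i\,\Pi_{\gamma_j}/\Pi_{\delta_j}=\log q_j+\varphi_j,\]
where $\varphi,\varphi_1,\varphi_2$ are algebraic over the field of germs of meromorphic functions. By the first paragraph $\varphi$ is not constant, and
\begin{equation}\label{eq:logs}
d\varphi\wedge(dq_j/q_j+d\varphi_j)=0\qquad(j=1,2).
\end{equation}

Expand $\varphi,\varphi_1,\varphi_2$ in a field $L((q_1^{1/n}))((q_2^{1/n}))$, where $L$ is the algebraic closure of the field of germs in $z$. Put $\vartheta_j=q_j\partial/\partial q_j$. Every element in the image of $\vartheta_j$ has constant term $0\in L$. If $\varphi\in L$, then $\partial\varphi/\partial z_l\neq0$ for some $l$, and \eqref{eq:logs} gives $1+\vartheta_1\varphi_1=0$, which is impossible.

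So $\varphi\notin L$. Let $\psi$ be $\varphi$ minus its constant term, and let $q_1^{m_1}q_2^{m_2}\neq1$ be the leading monomial of $\psi$. Then $\ell_j=\vartheta_j\psi/\psi$ has constant term $m_j$, and $\vartheta_2\ell_1=\vartheta_1\ell_2$. The $dq_1\wedge dq_2$-components of \eqref{eq:logs} now read
\[\ell_2=\vartheta_2(\ell_1\varphi_1)-\vartheta_1(\ell_2\varphi_1),\qquad-\ell_1=\vartheta_2(\ell_1\varphi_2)-\vartheta_1(\ell_2\varphi_2).\]
Taking constant terms gives $m_1=m_2=0$, a contradiction.
\end{proof}

The second lemma is a form of Manin's theorem of the kernel \cite{Manin}.

\begin{lemma}\label{le:kernel}
Let $D,D_0$ be divisors of degree $0$ on $H_F$ and let $c\in\BC$. Suppose that some admissible $\eta'$ with residue divisor $D-cD_0$ satisfies $\nabla\eta'=0$. Then $[D]\in\BQ[D_0]$ in $J(F)\otimes\BQ$.
\end{lemma}
\begin{proof}
Spread everything out over a smooth variety $S$ whose function field $K'$ is finite over $K$. We may assume that the poles of $\eta'$ and the supports of $D,D_0$ form a union $\Sigma$ of disjoint sections. Then $\eta'$ defines a $\pi_1(S,s)$-invariant class in $H^1(H_s\setminus\Sigma_s,2\pi i\BQ)\otimes\BC$. Apply a $\BQ$-linear projection $\BC\to\BQ$ and clear denominators. We obtain an invariant class in $H^1(H_s\setminus\Sigma_s,2\pi i\BZ)$ with residue divisor $E=nD-n_0D_0$, where $n\neq0$.

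By Kummer theory, the reduction of this class modulo $m$ corresponds to a function, up to $m$-th powers, with divisor $E-mE_m$. The class $[E_m]\in J_s$ is well defined and invariant under monodromy. Hence $[E]$ is divisible by every $m$ in $J(K')$. This group is finitely generated by Lemma~\ref{le:monodromy} and the Lang--N\'eron theorem \cite{LN}. So $[E]=0$.
\end{proof}

\subsection{Integrating the relation}
We use twice the elementary fact that lines in a projective space which meet pairwise are either coplanar or concurrent.

\begin{proof}[Proof of Proposition~\ref{prop:generic}(ii)]
\emph{Step 1: finding the point $P$.} There are a hyperplane $W'=\ker\lambda\subset W$ and a rational function $u$ such that
\begin{equation}\label{eq:u}
\langle\alpha,\nabla_t\eta\rangle=\alpha(t)u(t)\qquad\text{for all }\alpha\in W'.
\end{equation}
If $v(t)\wedge a(t)$ vanishes identically, any hyperplane will do. Otherwise $v(t)$ and $a(t)$ span a line in $\BP(W^*)$ for almost all $t$. These lines meet pairwise by Lemma~\ref{le:relation}. They are not coplanar, because the $v(t)$ span $W^*$ and $g\geq4$. So they pass through a common point $[\lambda]$, and \eqref{eq:u} follows.

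The left side of \eqref{eq:u} is a polynomial of degree $\leq2g-2$. View $W'$ as a linear system of degree $g-1$ on $\BP^1$. It has either no base point or one simple base point $x_0$. Therefore $u(t)=\eta_1(t)+c\,\eta_0(t)$ with $\eta_1\in W$ and $c\in F$, where
\[\eta_0=\begin{cases}
\dfrac{y_0}{x-x_0}\dfrac{dx}y&\text{if $x_0$ lies under a non-Weierstrass point }P=(x_0,y_0),\\[2ex]
\dfrac1{x-x_0}\dfrac{dx}y&\text{if }f(x_0)=0,\\[2ex]
x^g\,dx/y&\text{if }x_0=\infty.
\end{cases}\]
If there is no base point we take $\eta_0=0$ and $c=0$. In all cases $\eta_0$ is admissible, its residue divisor $D_0$ is $P-\tau P$ or $0$, and $\alpha\eta_0$ is regular for $\alpha\in W'$. Replace $\eta$ by $\eta-\eta_1$ and put
\[\theta=\nabla\eta-c\nabla\eta_0\in V\otimes\Omega.\]
By Lemma~\ref{le:formula}(a) and the flatness of $\nabla$,
\begin{equation}\label{eq:theta}
\langle\alpha,\theta\rangle=0\quad\text{for }\alpha\in W',\qquad\nabla\theta=-dc\wedge\nabla\eta_0.
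\end{equation}

\emph{Step 2: we have $\theta=\omega\otimes r$ and $dc\in Fr$ for some $\omega\in V$ and $r\in\Omega$.} The orthogonal complement of $W'$ in $V$ is $W\oplus F\omega_0$ for some $\omega_0$. So $\theta=\omega_0\otimes r+b$ with $r\in\Omega$ and $b\in W\otimes\Omega$. Write $b_t=b(\xi_t)\in W$. Let $v'(s)\in W'^*$ be the restriction of $v(s)$, and let $\ell(s)\in W'^*$ be the $F$-linear form $\alpha\mapsto\langle\nabla_s\alpha,\omega_0\rangle$.

Take the exterior derivative of $\langle\alpha,\theta\rangle=0$ and evaluate on $(\xi_s,\xi_t)$. By \eqref{eq:theta} and Lemma~\ref{le:formula}(a) we get
\[\langle\nabla_s\alpha,\theta(\xi_t)\rangle-\langle\nabla_t\alpha,\theta(\xi_s)\rangle=dc(s)\,\alpha(t)\eta_0(t)-dc(t)\,\alpha(s)\eta_0(s).\]
The same lemma gives $\langle\nabla_s\alpha,b_t\rangle=-\alpha(s)b_t(s)$. Hence
\begin{equation}\label{eq:lines}
r(t)\ell(s)-r(s)\ell(t)=B(s,t)v'(s)-B(t,s)v'(t),\qquad B(s,t)=b_t(s)-dc(t)\eta_0(s).
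\end{equation}

For general $s,t$ the vectors $v'(s),v'(t)$ are independent. So $B=0$ if $r=0$. Suppose $r\neq0$, and divide \eqref{eq:lines} by $r(s)r(t)$. We see that the affine lines $\ell(s)/r(s)+Fv'(s)$ meet pairwise. More precisely, the lines with parameters $s$ and $t$ both contain the point
\[\frac{\ell(s)}{r(s)}-\frac{B(s,t)}{r(s)r(t)}v'(s).\]
Their directions span $W'^*$, which has dimension $g-1\geq3$, so they are not coplanar. Hence they are concurrent, and $B(s,t)/r(t)$ is independent of $t$.

In both cases the element $b-\eta_0\otimes dc$ of $(W+F\eta_0)\otimes\Omega$ lies in $(W+F\eta_0)\otimes r$. Either $\eta_0\notin W$, or both $\eta_0$ and $c$ vanish. So $b\in W\otimes r$ and $dc\in Fr$, as claimed.

\emph{Step 3: conclusion.} Suppose that $dc=0$, so that $c\in\BC$. Then $\nabla\theta=0$, and Lemma~\ref{le:rankone} gives $\nabla(\eta-c\eta_0)=\theta=0$. By Lemma~\ref{le:kernel}, $2\nu=[D]\in\BQ[D_0]$. Thus $\nu$ is torsion or lies in $\BQ\mu(P)$.

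Suppose that $dc\neq0$. Then we may write $\theta=\omega\otimes dc$. Comparing $\nabla\theta=-dc\wedge\nabla\omega$ with \eqref{eq:theta}, we find $\nabla\eta_0-\nabla\omega=\omega'\otimes dc$ for some $\omega'\in V$. This element is killed by $\nabla$, so it vanishes by Lemma~\ref{le:rankone}. Therefore $\nabla\eta=\omega\otimes dc+c\nabla\omega=\nabla(c\omega)$. Lemma~\ref{le:kernel}, applied to $\eta-c\omega$, shows that $\nu$ is torsion.
\end{proof}

\section{Rational curves on a Jacobian Kummer threefold}\label{sec:three}

\subsection{Algebraic solutions of the Euler--Poisson--Darboux equation}
For a constant $a$ put $\sigma_a=\sqrt{(p-a)(q-a)}$. The function $1/\sigma_a$ is a solution of
\begin{equation}\label{eq:EPD}
2(p-q)U_{pq}=U_p-U_q.
\end{equation}

\begin{lemma}\label{le:EPD}
Let $L\subset\BC$ be an algebraically closed field. Every solution of \eqref{eq:EPD} which is algebraic over $L(p,q)$ is uniquely a finite sum
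\[U=R+\sum_aR_a\,\sigma_a^{-2j_a-1}\]
over distinct $a\in L$, with $R,R_a\in L[p,q]$, integers $j_a\geq0$, and $R_a(a,q)\neq0$. If $j_a=0$, then $R_a\in L$.
\end{lemma}
\begin{proof}
Uniqueness holds because $1$ and the $\sigma_a$ are linearly independent over $\BC(p,q)$. Using automorphisms of $\BC/L$, it reduces us to the case $L=\BC$.

Expand a branch of $U$ as $\sum b_\theta\varphi^\theta$ at a general point of an irreducible curve $\varphi=0$ other than the diagonal. Suppose that exponents outside $\BZ_{\geq0}$ occur, and let $\theta$ be the least. The coefficient of $\varphi^{\theta-2}$ in \eqref{eq:EPD} shows that $\varphi_p\varphi_q=0$ on the curve. So $p$ or $q$ is constant on it. Along the diagonal, write $U=\sum b_\theta(\frac{p+q}2)(\frac{p-q}2)^\theta$. Then \eqref{eq:EPD} becomes $\theta^2b_\theta=b_{\theta-2}''$, so only exponents in $2\BZ_{\geq0}$ occur.

It follows that $U$ is a finitely valued holomorphic function on $(\BC\setminus S)^2$ for some finite set $S$, and that every branch at a general point of the diagonal is symmetric in $p$ and $q$. Let $M$ be the span of these branches. By symmetry, for each loop $\gamma$ in $\BC\setminus S$ the loops $(\gamma,1)$ and $(1,\gamma)$ act identically on $M$. Since the two factors commute, the finite monodromy group is abelian. So $U$ is a sum of eigenfunctions for distinct characters. Each of them is a solution of the form
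\[R(p,q)\prod_{a\in S}\big((p-a)(q-a)\big)^{\theta_a},\]
with $\theta_a\in\BQ$ and $R$ a symmetric polynomial such that $R(a,q)\neq0$ for all $a\in S$.

Suppose that $\theta_a\neq0$, and let $b(q)$ be the coefficient of $(p-a)^{\theta_a}$ in this solution. The lowest term of \eqref{eq:EPD} gives $2(a-q)b'=b$. So $R(a,q)\prod_{a'}(q-a')^{\theta_{a'}}$ is a constant multiple of $(q-a)^{-1/2}$. Hence $\theta_a\in-\frac12-\BZ_{\geq0}$, and $\theta_{a'}\in\BZ$ for $a'\neq a$. The same argument applied to $a'$ forces $\theta_{a'}=0$. Finally, if $\theta_a=-\frac12$, then $R(a,q)$ is a constant $c$. Subtracting $c/\sigma_a$ leaves either zero or a solution of the same form with $\theta_a>0$, and the latter has just been excluded.
\end{proof}

\subsection{The rational points}
Let $K$ and $H$ be as in Theorem~\ref{thm:three}, and put $f=x^4-x-1$. The curve $H$ is a double cover, branched at $8$ points, of a conic with a rational point. So it is hyperelliptic of genus $3$. The polynomial $f$ has Galois group $S_4$. The Jacobian of $E:y^2=f(x)$ has non-integral $j$-invariant $1728\cdot256/283$, so it has no complex multiplication.

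\begin{proposition}\label{prop:three}
Outside a proper closed subset of $X$, every point of $X(K)$ is tautological.
\end{proposition}
\begin{proof}
Put $k=\ov{\BQ(p,q)}$ and $s=\sqrt t$. Let $C$ be the curve $y^2=f(x)(x-p)(x-q)$ of genus $2$, and let $A=\Jac(C)$. By Lemma~\ref{le:monodromy}, $A_k$ is simple with endomorphism ring $\BZ$, and it is not isogenous to an abelian variety defined over $\ov\BQ$. The maps $(x,y)$ and $(x,yw)$ induce a $K$-isogeny from $J$ to the product of $\Jac(E)$ and the twist $A^t$.

\emph{Step 1: from a point to a curve.} Let $\nu\in J^d(K)$ have components $\nu_1\in\Jac(E)^d(K)$ and $\nu_2\in A^{dt}(K)$. Discarding a proper closed subset, we assume that $2\nu_1\neq0$ and $2\nu_2\neq0$. Let $D$ be the smooth projective $k$-curve with function field $k(s,\sqrt d)$. Then $\nu_1,\nu_2$ define morphisms $\varphi_1:D\to\Jac(E)$ and $\varphi_2:D\to A$.

If $d$ were a square in $k(s)$, both would be constant. But one of $d$ and $dt$ is a non-square in $k(t)$, so the corresponding $\nu_i$ would equal its negative. Hence $D$ is a double cover of the $s$-line. Both $\varphi_i$ are odd under its involution, and so both are non-constant.

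\emph{Step 2: the differential equation.} Write $\nu_1=(u,y_1)$ in a short Weierstrass model over $\BQ$, and put $\omega=du/y_1$. Then $p,q,u$ form a transcendence basis of $K$, and partial derivatives will refer to this basis. Identify differentials on $C$ with invariant forms on $A$, and define
\[\varphi_2^*(dx/y)=U\omega,\qquad\varphi_2^*(x\,dx/y)=U'\omega.\]
Then $U,U'\in sK$, and $U\neq0$ because $A$ is simple.

Regard $q$ as a constant, and spread $C$ and $D$ out to families over a curve \'etale over the $p$-line. The form $(x-p)dx/y$ is regular on the total space of $C$, and its exterior derivative is $-\frac12dp\wedge dx/y$. There is a unique effective divisor $Q_1+Q_2$ with $\nu_2=[Q_1+Q_2]-K_C$. The sum of the pullbacks of $(x-p)dx/y$ along $Q_1$ and $Q_2$ descends to a regular $1$-form $\beta$ on the total space of $D$, after shrinking the base. The form $\omega$ is regular and closed there.

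Both $\beta$ and $\omega$ are odd. So $\beta\wedge\omega$ is the product of $dp$ with an even holomorphic differential on $D$, and hence it is zero. Thus $\beta=(U'-pU)\omega$. Taking exterior derivatives gives $(U'-pU)_p=-U/2$. Together with the same argument for $q$, this yields
\[U'_p=pU_p+U/2,\qquad U'_q=qU_q+U/2.\]
Equating the mixed derivatives of $U'$ shows that $U$ satisfies \eqref{eq:EPD}.

\emph{Step 3: the shape of $U$.} Let $L=\ov{\BQ(u)}\subset\ov K$. It is linearly disjoint from $k$ over $\ov\BQ$. Apply Lemma~\ref{le:EPD} over $L$. Let $a_1,\dots,a_m$ be those $a$ in the decomposition of $U$ which are transcendental, and put $\sigma_i=\sigma_{a_i}$. The sum $U_0$ of the remaining terms lies in $kL$.

A $\ov\BQ$-embedding $L\to k$ with $a_i\mapsto p$ defines a place of $kL/k$. Since $q$ is transcendental over the image of $L$, the function $\sigma_i^2$ has a simple zero at this place, while $R_{a_i}$, $\omega$ and the $\sigma_l^2$ with $l\neq i$ have neither zero nor pole. In particular the $\sigma_i^2$ are independent modulo squares in $kL$. After adjoining $\sigma_i$, the form $\omega$ has a simple zero at this place, the $i$-th term of $U$ has a pole of order $2j_{a_i}+1$, and all other terms are regular. As $U\omega$ is holomorphic, $j_{a_i}=0$.

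Say that a differential of $\ov K/k$ is \emph{of type $A$} if it is a sum of pullbacks of invariant forms along points of $A(\ov K)$. These differentials form a $k$-vector space stable under all automorphisms of $\ov K/k$. Taking traces, we see that if a non-zero one lives on a curve, then $A$ is an isogeny factor of its Jacobian. In particular none lives on a curve defined over $\ov\BQ$. Changing the signs of the $\sigma_i$ over $kL$ shows that $U_0\omega$ and each of the other $m$ terms of $U\omega$ are of type $A$. Hence $U_0=0$, and
\[U=\sum_{i=1}^mc_i/\sigma_i,\qquad m\geq1,\quad c_i\in L^\times.\]

\emph{Step 4: the Riemann--Hurwitz formula.} The field $L_0=L\cap k(s)$ is finite over $\ov\BQ(u)$, and $\Gal(\ov K/k(s))$ surjects onto $\Gal(L/L_0)$. By uniqueness in Lemma~\ref{le:EPD}, the latter group permutes the pairs $(a_i,c_i^2)$. So the conjugates of $U$ over $kL_0$ are the $2^m$ sums $\sum\pm c_i/\sigma_i$, and the Galois group acts on them through signed permutations.

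Call the \emph{index} of a permutation its degree minus its number of cycles. The fields $kL_0\subset kL_0(U)$ lie in $k(s)$, so they have genus $0$. Hence the indices of the local monodromies of this extension sum to $2^{m+1}-2$.

Let $\delta$ be the sum of the degrees $[L_0(a_i):\ov\BQ(a_i)]$, taken over representatives of the Galois orbits. This is the number of places of $kL_0$ above which some $a_i$ takes the value $p$. There are $\delta$ further such places for $q$. At each of them the monodromy changes exactly one sign, so it has index $2^{m-1}$. Therefore $\delta=1$. Writing $a=a_1$, we conclude that $\ov\BQ(a)$ is an extension of $L_0$ of degree $m$, and that the $a_i$ are the conjugates of $a$. The indices at all remaining places sum to $2^m-2$.

Consider a branch point of $\ov\BQ(a)/L_0$ whose monodromy in $S_m$ has index $e$. A signed permutation above it fixes at most $2^{m-e}$ of the $2^m$ sums. So its index is at least $2^{m-1}(1-2^{-e})$. Above an $m$-cycle with $m\geq3$ the index is at least $2^{m-1}$. Indeed, each power with exponent not divisible by $m$ fixes at most $2^{m-2}$ sums. By Burnside's lemma the number of cycles is then at most $2^m(\frac1m+\frac{m-1}{4m})\leq2^{m-1}$.

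The numbers $e$ are at most $m-1$, and they sum to $2m-2$. Suppose that $m\geq3$. The inequality $\sum(1-2^{-e})<2$ leaves two possibilities: two $m$-cycles, or $m=3$ with two transpositions and a $3$-cycle. Each contributes at least $2^m$, which is too much. So $m\leq2$.

If $m=1$, no remaining place ramifies. If $m=2$, only the two branch points of $\ov\BQ(a)/L_0$ do, each with index $1$ and hence with monodromy of order $2$. In either case $k(a,c_1/\sigma_1)/k(a)$ is unramified at all points of $\BP^1(\ov\BQ)$. So $c_1^2\in\ov\BQ(a)$ has even order everywhere, and $c_1\in\ov\BQ(a)$.

\emph{Step 5: conclusion.} Let $B\subset\BP^1(\ov\BQ)$ be the branch locus of $\ov\BQ(a,y_1)/\ov\BQ(a)$. The differential $c_1\omega/\sigma_1$ is of type $A$, and it lives on the double cover of the $a$-line branched at $B\cup\{p,q\}$. By Lemma~\ref{le:monodromy} the Jacobian of this cover is simple, so it is isogenous to $A$. Comparing the values of $p$ at which the local monodromy is infinite, we find that $B$ is the set of roots of $f$.

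Suppose that $m=2$. Then $a_2=\iota(a_1)$ for an involution $\iota\in\mathrm{PGL}_2(\ov\BQ)$. It fixes $u$, so it preserves $B$. Since $U^2\in K$, the group $\Gal(\ov K/K)$ preserves $\{a_1,a_2\}$, and therefore $\iota$ is defined over $\BQ$. So the permutation of $B$ induced by $\iota$ is central in $S_4$. Then $\iota$ fixes four points, which is absurd.

Hence $m=1$, and $a\in K$. Put $P=(a,\sqrt{f(a)},s\sigma_1)\in H(\ov K)$. Its images $P_1$ on $E$ and $P_2$ on $C$ are defined over $k(D)$. The map $\varphi_1$ factors through $P_1:D\to E$ and is odd, so $\nu_1\in\BQ(P_1-\tau P_1)$. The form $\varphi_2^*(dx/y)=c_1\omega/\sigma_1$ is pulled back along $P_2:D\to C$. So the two homomorphisms
\[(\deg P_2)\,\varphi_{2*}\quad\text{and}\quad\varphi_{2*}\circ P_2^*\circ P_{2*}\]
from $\Jac(D)$ to $A$ pull $dx/y$ back to the same form. As $A$ is simple they are equal. Thus $\varphi_{2*}\in\BQ P_{2*}$, and since $\varphi_2$ is odd, $\nu_2\in\BQ(P_2-\tau P_2)$.

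It follows that $\nu\in(\End_K(J)\otimes\BQ)\mu(P)$. Since $a\in K$ and neither $\nu_i$ is torsion, the two relations also show that $P_1\in E^d(K)$ and $P_2\in C^{dt}(K)$. This means that $P\in H^d(K)$, so $\pi(\nu)$ is tautological.
\end{proof}

\section{Hilbert Property for Jacobian Kummer varieties}\label{sec:proofs}

\subsection*{Proof of Theorem~\ref{thm:positive}}
Regard $G$ as a finite \'etale group scheme over $K$, and put $X^1=\Alb^1(C)/G$. Let $m=|G|$, and let $h$ be the class of a fibre of $C\to\BP^1_K$. For $n\equiv1\bmod m$ the $K$-morphism
\[\psi_n:C\to\Alb^1(C),\qquad P\mapsto nP-\tfrac{n-1}mh,\]
is $G$-equivariant. So it induces a morphism $\ov\psi_n:\BP^1_K\to X^1$.

Let $Y_i\to X^1$ be finitely many covers of degree $>1$. Let $X^0\subset X^1$ be any dense open set over which these covers and $\Alb^1(C)$ are \'etale. We must find a point of $X^0(K)$ which lifts to no $Y_i(K)$. As $K$ is Hilbertian, it suffices to find $n$ such that $U_n=\ov\psi_n^{-1}(X^0)$ is non-empty and each $U_n\times_{X^1}Y_i$ is geometrically irreducible. For this we may descend to a finitely generated field and then extend scalars to $\BC$.

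Let $Y\to X^1$ be the common Galois closure of $\Alb^1(C)$ and the $Y_i$. Take a large $n\equiv1\bmod\deg(Y/X^1)$. By Proposition~\ref{prop:bertini}, $U_n$ is non-empty and the pullback of $Y\to\Alb^1(C)$ to $C|_{U_n}$ is irreducible. The map $C|_{U_n}\to U_n\times_{X^1}\Alb^1(C)$ is a morphism of $G$-torsors, hence an isomorphism. So $U_n\times_{X^1}Y$ is irreducible, and so are its quotients $U_n\times_{X^1}Y_i$.

Now let $C=H$ be hyperelliptic. Translation by a point of $T(K)$ identifies $X^1$ with $X=\Kum(J)$. If $g=2$, then $X^1$ and $X$ are always $K$-birational by \cite[Chapter 16]{CF}; see also \cite[Theorem 3.5]{GH}. This gives the second assertion.\qed

\subsection*{Proof of Theorem~\ref{thm:rank}}
Apply the M\"obius transformation which sends $w_{2g},w_{2g+1},w_{2g+2}$ to $0,1,\infty$. This shows that
\[k(w_1,\dots,w_{2g+2})=k'(e_1,\dots,e_{2g-1}),\qquad k'=k(w_{2g},w_{2g+1},w_{2g+2}),\]
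and that over this field $H_G$ is a quadratic twist of the curve of \S\ref{sec:generic}. Any finite amount of data involves only a finitely generated subfield $k''\subset k'$, which embeds in $\BC$. So Proposition~\ref{prop:generic}(i) holds over $\ov{K_G}$.

Let $\nu\in J^d(K_G)$ have infinite order. By Proposition~\ref{prop:generic}(ii), $\nu\in\BQ\mu(P)$ for some $P$, and by (i) this point is unique up to $\tau$. Uniqueness shows first that $P$ is algebraic over $k''(e_1,\dots,e_{2g-1})$. It shows next that $\Gal(\ov{K_G}/K_G)$ preserves $\{P,\tau P\}$, and that an element exchanges these points exactly when it negates $\nu$. So $P\in H_G^d(K_G)$.

Conversely, every non-Weierstrass point $P\in H_G^d(K_G)$ gives a point $\mu(P)\in J^d(K_G)$, which has infinite order by (i). Suppose that $P_1,P_2$ are two such points with different $x$-coordinates. Then $\mu(P_1)+\mu(P_2)\in\BQ\mu(P_3)$ for some $P_3$, which contradicts (i).\qed

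\subsection*{Proof of Theorem~\ref{thm:iff}}
For any hyperelliptic curve, the map $b\mapsto2b-h$ induces a surjective morphism $X^1\to X$. So over a Hilbertian field the rational points of $X$ are Zariski dense, by Theorem~\ref{thm:positive}. The same theorem gives the Hilbert Property if $G$ stabilises an odd partition. Otherwise $T(K_G)=\emptyset$. By Theorem~\ref{thm:rank}, every point of $X(K_G)$ is tautological or the image of a torsion point. So $X(K_G)$ is thin by Proposition~\ref{prop:thin}.\qed

\subsection*{Proof of Theorem~\ref{thm:three}}
Density follows as in the previous proof. An automorphism of $\ov K$ which fixes $\ov{\BQ(p,q)}$ and negates $\sqrt t$ acts on the $8$ Weierstrass points as an involution without fixed points. So it preserves no subset of odd size. The two parts of an odd partition of $8$ points have different sizes, so it cannot exchange them either. Hence $T(K)=\emptyset$, and $X(K)$ is thin by Propositions~\ref{prop:thin} and~\ref{prop:three}.\qed

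\end{document}
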